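\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{defn}[thm]{Definition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Volume preserving automorphisms of rational surfaces]{Volume preserving automorphisms of rational surfaces, pluricanonical eigenforms and Fatou sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be an automorphism of positive entropy of a complex rational surface. We show that $f$ can preserve a smooth volume form, which answers a question of Cantat, but never a real-analytic one. More precisely, a smooth invariant volume form exists if and only if $f$ multiplies some meromorphic pluricanonical form by a number of modulus one and the divisor of that form lies in the Fatou set. The condition on the divisor is shown to be automatic for anti-canonical curves, when the multiplier is not a root of unity. As an application, every Salem number which is the dynamical degree of a rational surface automorphism is also the dynamical degree of a volume preserving one.
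\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a non-singular complex projective surface and $f$ an automorphism of $X$ with positive topological entropy $\log\lambda$. By the Gromov--Yomdin theorem $\lambda$ is the spectral radius of $f^*$ on $H^2(X,\Z)$. According to Cantat, $X$ is either rational or a blow-up of a torus, a K3 surface or an Enriques surface (see \cite{C2}). On the last three surfaces a multiple of the canonical line bundle $K_X$ is trivial, and so all automorphisms preserve a canonical real-analytic volume form. Here, and throughout, a volume form is everywhere finite and strictly positive.

From now on $X$ is assumed to be \emph{rational}. A non-zero meromorphic section $\eta$ of $mK_X$, where $m\geq1$, will be called an \emph{eigenform} with \emph{multiplier} $\delta\in\C^*$ if
\[
f^*\eta=\delta\eta .
\]
When $|\delta|=1$ the measure $|\eta|^{2/m}$ is invariant. But it always has poles, and for $m=1$ its total mass is infinite. Cantat asked in \cite{C2} whether an automorphism of positive entropy of a rational surface can preserve a smooth, or just a continuous, volume form. The answer is affirmative. Recall that a \emph{Salem number} is an algebraic integer $\lambda>1$ whose other conjugates lie in the closed unit disc, at least one of them on the unit circle.

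\begin{thm}\label{thm:exist}
There are rational surface automorphisms of positive entropy which preserve a $C^\infty$ volume form. In fact, if $\lambda$ is a Salem number and $\log\lambda$ is the entropy of some rational surface automorphism, then it is the entropy of one preserving a $C^\infty$ volume form.
\end{thm}

This applies, for instance, to Lehmer's number, which gives the smallest possible entropy \cite{Mc}; see Example \ref{ex:lehmer} for explicit formulas. The theorem is deduced from a result about surfaces with an anti-canonical curve. If $H^0(X,-K_X)$ is non-trivial, then it is one-dimensional (Section \ref{sec:setup}) and the inverse of a generator is an eigenform with $m=1$. Its multiplier is called the \emph{determinant} of $f$. By the \emph{Fatou set} we mean the largest open set on which $\{f^n\}_{n\in\Z}$ is locally equicontinuous.

\begin{thm}\label{thm:anti}
Assume that $X$ has an effective anti-canonical divisor $D$ and that the determinant $\delta$ of $f$ is not a root of unity. If $|\delta|=1$, then $D$ is contained in the Fatou set and $f$ preserves a smooth volume form. If $|\delta|\neq1$, then $f$ preserves no continuous volume form.
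\end{thm}

No assumption is made on the singularities or the multiplicities of $D$. The main difficulty is that $D$ typically contains fixed points with infinitely many resonances. We avoid them by contracting $D$. At the resulting singular point the eigenvalues of an iterate of $f$ are \emph{positive} powers of one number, so that only finitely many resonances remain, and these turn out to be unobstructed. An invariant Bergman kernel then gives an invariant K\"ahler metric around $D$, which is used to remove the poles of $|\eta|^2$.

The next result shows that removing the zeros and poles of an eigenform inside the Fatou set is the only way to obtain a smooth invariant volume form.

\begin{thm}\label{thm:char}
An automorphism $f$ of positive entropy of a rational surface preserves a smooth volume form if and only if it has an eigenform $\eta$ whose multiplier has modulus one and whose zeros and poles are contained in the Fatou set. In that case $\eta$ may be chosen so that any continuous invariant volume form agrees with a constant multiple of $|\eta|^{2/m}$ on the supports of the Green currents of $f$.
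\end{thm}

In particular, such an automorphism has an invariant curve and a non-empty Fatou set. Hence neither the automorphisms without invariant curves found in \cite{BK1} nor the rational Kummer examples preserve a smooth volume form. To produce $\eta$ we show that an invariant volume form can be modified so that its Ricci curvature vanishes on the supports of the Green currents, and then solve a $\bar\partial$-equation on their complement.

In the last section it is shown that the regularity in Theorem \ref{thm:exist} cannot be improved to analyticity, in contrast to the case of tori, K3 surfaces and Enriques surfaces.

\begin{thm}\label{thm:analytic}
An automorphism of positive entropy of a rational surface preserves no real-analytic volume form.
\end{thm}

\subsection{Relations to previous work on rotation domains}

Automorphisms satisfying the assumptions of Theorem \ref{thm:anti} were constructed by Bedford--Kim \cite{BK1}, McMullen \cite{Mc} and Uehara \cite{U}. What is new here is the invariant volume form. For the maps in \cite{BK1,Mc}, rotation domains were obtained by linearizing at suitable fixed points, such as the singular point of the invariant cubic \cite[Section 5]{BK1}. The closest predecessor of the first statement in Theorem \ref{thm:anti} is \cite[Thm A]{BK2}, where a rotation domain containing certain compact curves is found in another explicit family. For the construction of a volume form it is essential to control \emph{all} the poles of $\eta$. For example, Blanc's groups have an invariant two-form with poles along an elliptic curve, but no smooth invariant volume form \cite{CD}.

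By \cite[Prop 1.1]{BK2}, a smooth invariant volume form forces every Fatou component to be a rotation domain of an iterate. Theorem \ref{thm:anti} thus gives this conclusion, as well as the recurrence of almost every point, for all the automorphisms with $|\delta|=1$ that it covers. For recent progress on rotation domains of projective K3 surfaces, where the volume form is given from the start, see \cite{Cao}.

\section{The construction of invariant volume forms and Lyapunov stable curves}

\subsection{Setup}\label{sec:setup}

We write $dd^c=\frac{i}{2\pi}\partial\bar\partial$. The facts in the first two paragraphs below may be found in \cite{C2}; see also \cite{C1,DS}.

\subsubsection{The Green currents}
By a theorem of Nagata, $X$ is obtained from $\PP^2$ by $r\geq10$ blow-ups. In particular $K_X^2<0$. Moreover, $X$ has no non-trivial holomorphic vector fields \cite{H}.

There are nef classes $\theta^\pm$ with $f^*\theta^\pm=\lambda^{\pm1}\theta^\pm$ and $\theta^+\cdot\theta^-=1$. The class $\theta^\pm$ contains a unique closed positive current $T^\pm$, called a \emph{Green current}. It satisfies $f^*T^\pm=\lambda^{\pm1}T^\pm$ and has continuous local potentials, so it puts no mass on curves. For any smooth closed real $(1,1)$-form $\omega$,
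\begin{equation}\label{eq:conv}
\lambda^{-n}(f^{\pm n})^*\omega\longrightarrow([\omega]\cdot\theta^\mp)\,T^\pm ,
\end{equation}
with uniform convergence of local potentials. Set $T:=T^++T^-$ and denote by $J^\pm$ and $J$ the supports of $T^\pm$ and $T$, respectively.

\subsubsection{Periodic curves}
An irreducible curve $C$ is periodic iff $(\theta^++\theta^-)\cdot C=0$. There are finitely many such curves and their intersection matrix is negative definite. Denote their union by $P$. By \cite{Gr}, any connected curve in $P$ can be contracted to a normal singular point. We denote by
\[
\pi:X\longrightarrow Y
\]
the contraction of all the connected components of $P$. The big and nef class $\theta^++\theta^-$ is the sum of the class of a K\"ahler form $\kappa$ and the class of an effective $\R$-divisor supported on $P$. Hence there is a continuous function $\psi$ on $X\setminus P$ such that
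\begin{equation}\label{eq:psi}
\psi\leq0,\qquad dd^c\psi=\kappa-T\quad\text{on }X\setminus P.
\end{equation}
The sets $J^\pm$ and $P$ do not change when $f$ is replaced by a positive iterate. The divisor of an eigenform is invariant and thus supported on $P$. In particular, an eigenvector of $f^*$ in $H^0(X,-K_X)$ has a negative definite divisor and therefore spans $H^0(X,-K_X)$.

\subsubsection{Small divisors}
A number $\delta$ is said to be \emph{Diophantine} if $|\delta|=1$ and there are $c,\tau>0$ such that $|\delta^n-1|\geq cn^{-\tau}$ for all $n\geq1$. Non-zero integer powers and roots of Diophantine numbers are Diophantine. Almost every point of the unit circle is Diophantine and so is, by Baker's theorem \cite[Thm 3.1]{Ba}, every algebraic number of modulus one which is not a root of unity.

We will use the following theorem of R\"ussmann \cite{Ru} (see also \cite{Ra}). Let $F$ be a germ of a biholomorphism of $(\C^N,0)$ with linear part $\mathrm{diag}(\nu_1,\dots,\nu_N)$. Assume that $F$ is formally linearizable and that those of the numbers $\nu_1^{q_1}\cdots\nu_N^{q_N}-\nu_i$, $|q|\geq2$, which are non-zero have modulus at least $c|q|^{-\tau}$. Then $F$ is holomorphically linearizable.

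\subsubsection{Isometries}\label{sec:isom}
The isometries of a connected Riemannian manifold, complete or not, form a Lie group. If a sequence of isometries keeps one point in a compact set, then a subsequence converges in this group \cite[Sections I.4 and VI.3]{KN}.

\subsection{Invariant Bergman kernels}

\begin{defn}
An invariant curve $Z$ is \emph{Lyapunov stable} if it has arbitrarily small open neighborhoods $V$ such that $f(V)=V$.
\end{defn}

An invariant curve in the Fatou set is Lyapunov stable: take $V=\bigcup_{n\in\Z}f^n(V_1)$ for a small neighborhood $V_1$ of the curve. The next proposition thus contains the ``if'' part of Theorem \ref{thm:char}. In its proof we pass from an invariant measure to an invariant norm on a space of sections, and then to the Kodaira map. This technique is applied to holomorphic flows on compact manifolds in \cite[Section 2]{Ber}.

\begin{prop}\label{prop:glue}
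Let $\eta$ be an eigenform whose multiplier has modulus one and $Z$ a Lyapunov stable invariant curve containing its zeros and poles. Then some invariant neighborhood of $Z$ carries an invariant K\"ahler form, $Z$ is contained in the Fatou set, and $f$ preserves a smooth volume form on $X$.
\end{prop}

\begin{proof}
Since the intersection matrix of $Z$ is negative definite, there is an effective divisor $A$ with support $Z$ which has the same negative intersection number with all the components of $Z$. It is determined by this number and hence invariant. The line bundle $\OO(-A)$ is ample relative to the contraction of $Z$ \cite{Gr}. After replacing $A$ by a large multiple we may therefore fix a neighborhood $V_0$ of $Z$ such that the sections of $\OO(-A)$ over $V_0$ generate its one-jets at every point. We may also assume that these sections, viewed as holomorphic functions, are locally square integrable with respect to $|\eta|^{2/m}$.

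Take an invariant neighborhood $V\Subset V_0$ of $Z$ and set
\[
\mathcal H:=\Big\{s\in H^0(V,\OO(-A)):\ \int_V|s|^2|\eta|^{2/m}<\infty\Big\}.
\]
Locally, the density of $|\eta|^{2/m}$ is bounded from below by $|g|^2$ for a holomorphic function $g\not\equiv0$. Hence convergence in $\mathcal H$ implies locally uniform convergence of sections, and $\mathcal H$ is a Hilbert space. The operator $f^*$ is unitary on $\mathcal H$. Thus the smooth function $B:=\sum|s_i|^2$, where $(s_i)$ is any orthonormal basis, is $f$-invariant.

Since $\mathcal H$ contains the restrictions of all sections over $V_0$, we can locally write $B=|s_A|^2e^{v}$, where $s_A$ is an equation of $A$ and $v$ is smooth and strictly plurisubharmonic. Accordingly,
\[
\omega:=dd^c\log B-[A]
\]
is an invariant K\"ahler form on $V$. On a smaller invariant neighborhood $V'\Subset V$ of $Z$ it is comparable to $\kappa$, so $V'$ is contained in the Fatou set.

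Finally, $B$ vanishes precisely on $Z$, so $B\geq2\epsilon$ on $\partial V'$ for some $\epsilon>0$. Let $\chi_0:\R\to[0,1]$ be smooth, equal to $1$ close to $0$ and equal to $0$ on $[\epsilon,\infty[$. The function $\chi$ defined as $\chi_0(B)$ on $V'$ and as $0$ elsewhere is smooth and invariant, and
\[
\mu:=\chi\,\omega^2+(1-\chi)|\eta|^{2/m}
\]
is a smooth invariant volume form.
\end{proof}

\subsection{Stability of anti-canonical curves}

In the rest of this section $D$ is an effective anti-canonical divisor, $Z$ is its support, and $\eta$ is a two-form with divisor $-D$ and multiplier $\delta$. The curve $Z$ is non-empty and connected, since $H^1(X,K_X)=0$ gives $H^0(D,\OO_D)=\C$. For contracting automorphisms of surface singularities, a structure theorem related to the following result was proved by Favre--Ruggiero \cite{FR}, also by an analysis of the dual graph.

\begin{prop}\label{prop:stable}
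If $\delta$ is Diophantine, then $Z$ is Lyapunov stable.
\end{prop}

\begin{proof}
If $V$ is invariant under $f^k$, then $\bigcap_{0\leq j<k}f^j(V)$ is invariant under $f$. We are thus free to replace $f$ by an iterate. Repeatedly blowing up the points where the total transform of $Z$ does not have simple normal crossings gives a surface $X'$ to which $f$ lifts and on which the preimage $Z'=\bigcup E_i$ of $Z$ has simple normal crossings. It is connected and negative definite. We may assume that $f$ preserves every $E_i$ and fixes every node of $Z'$. Set $a_i:=1+\ord_{E_i}\eta$.

\emph{Step 1: Some component $E$ of $Z'$ is fixed pointwise by an iterate of $f$.}

The restriction of $f$ to $E_i$ has finite order if $E_i$ has genus at least two, or is rational with at least three nodes. The same is true in genus one, since $f$ preserves the normal bundle of $E_i$, which has non-zero degree. So assume that each $E_j$ is rational and contains $n_j\leq2$ nodes. By adjunction,
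\[
\Big(\sum_ia_iE_i\Big)\cdot E_j=(K_{X'}+Z')\cdot E_j=n_j-2\leq0.
\]
All the entries of the inverse of the intersection matrix of a connected negative definite curve are strictly negative. Hence, if some $n_j<2$, then all $a_i>0$, contradicting that $\eta$ has poles. If all $n_j=2$, then all $a_i=0$, so $\eta$ has simple poles along both branches at a node. Its iterated residue there is non-zero and preserved by $f$. This forces $\delta=1$, which is again a contradiction.

Passing to an iterate, $f$ thus fixes a component $E$ pointwise and acts on its normal bundle by a constant $\nu$. In local coordinates where $E=\{w=0\}$,
\begin{equation}\label{eq:normal}
f(z,w)=\big(z+O(w),\ \nu w+O(w^2)\big).
\end{equation}
Comparing the leading terms of $f^*\eta$ and $\eta$ along $E$ gives $\delta=\nu^{a}$, where $a=1+\ord_E\eta$. Hence $a\neq0$ and $\nu$ is Diophantine.

\emph{Step 2: Let $(R,\m)$ be the local ring of the normal singularity $(S,0)$ obtained by contracting $Z$. For every $M\geq2$ the action of $f^*$ on $\m/\m^M$ is diagonalizable and its eigenvalues are positive powers of $\nu$.}

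Set $I_k:=\{g\in R:\ord_Eg\geq k\}$, so that $I_1=\m$. By formula \eqref{eq:normal}, $f^*-\nu^k$ maps $I_k$ into $I_{k+1}$. By Izumi's theorem \cite{Iz}, $\ord_E$ is bounded from above by a constant times the $\m$-adic order. Hence $I_k\subset\m^M$ for some $k$, and
\[
\prod_{j=1}^{k-1}(f^*-\nu^j)=0\quad\text{on }\m/\m^M.
\]
Since the numbers $\nu^j$ are distinct, this proves Step 2.

\emph{Step 3: Linearization.}

Let $\nu^{w_1},\dots,\nu^{w_N}$, where $w_i\geq1$, be the eigenvalues of $f^*$ on $\m/\m^2$, and fix $M>\max w_i$. By Step 2 there are $x_1,\dots,x_N\in\m$, inducing a basis of $\m/\m^2$, such that $f^*x_i-\nu^{w_i}x_i\in\m^M$. They embed $(S,0)$ in $(\C^N,0)$, and $f$ becomes the restriction of a holomorphic germ of the form
\[
F(x)=(\nu^{w_1}x_1,\dots,\nu^{w_N}x_N)+O(|x|^M).
\]
If $q$ is a multi-index with $|q|\geq M$, then $\sum_jq_jw_j>w_i$ for all $i$. Thus there are no resonances in degree $\geq M$. As $F$ has no non-linear terms of lower degree, it is formally linearizable. Since $\nu$ is Diophantine, R\"ussmann's theorem shows that $F$ is holomorphically conjugate to its linear part, which is unitary. Hence $0$ has arbitrarily small $F$-invariant neighborhoods. Intersecting them with $S$ and pulling back to $X$ concludes the proof.
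\end{proof}

For reduced anti-canonical cubics the following lemma is contained in \cite{Mc}.

\begin{lem}\label{lem:alg}
The determinant $\delta$ is an algebraic number.
\end{lem}

\begin{proof}
Applying a field automorphism $\sigma$ of $\C$ to $(X,f,\eta)$ gives a triple of the same kind with determinant $\sigma(\delta)$. The entropy is unchanged, since the action on the Picard group is. If $\delta$ is transcendental we may thus assume that it is both transcendental and Diophantine.

By Propositions \ref{prop:stable} and \ref{prop:glue}, $f$ is then an isometry of a K\"ahler metric on a connected invariant neighborhood $V$ of $Z$. Since $Z$ is compact and invariant, the closure $G$ of $\{f^n\}$ in the isometry group of $V$ is a compact abelian Lie group, consisting of holomorphic maps. It acts on $\C\eta$ by a continuous character whose image is infinite, so the differential of the character is non-zero. Hence there is an $f$-invariant holomorphic vector field $\xi$ on $V$ such that the contraction $\beta:=\iota_\xi\eta$ satisfies $d\beta=c\eta$ with $c\neq0$.

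The form $\beta$ is a section of $\Omega^1_X(D)$ over $V$ with $f^*\beta=\delta\beta$. It is not holomorphic, since $\eta$ is not. Its polar part is therefore a non-zero eigenvector, with eigenvalue $\delta$, in the middle term of the equivariant exact sequence
\[
H^0\big(X,\Omega^1_X(D)\big)\longrightarrow H^0\big(X,\Omega^1_X(D)/\Omega^1_X\big)\longrightarrow H^1(X,\Omega^1_X).
\]
The first term vanishes, because $\Omega^1_X(D)$ is isomorphic to the tangent bundle. Thus $\delta$ is an eigenvalue of $f^*$ on $H^1(X,\Omega^1_X)=H^2(X,\Z)\otimes\C$, contradicting its transcendence.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:anti} and \ref{thm:exist}}

If $|\delta|=1$ and $\delta$ is not a root of unity, then $\delta$ is Diophantine, by Lemma \ref{lem:alg} and Baker's theorem. The first statement of Theorem \ref{thm:anti} thus follows from Propositions \ref{prop:stable} and \ref{prop:glue}. Conversely, if $\mu$ is a continuous invariant volume form, then the positive continuous function $w:=|\eta|^2/\mu$ on $X\setminus Z$ satisfies $w\circ f=|\delta|^2w$. Poincar\'e recurrence gives $|\delta|=1$. This proves Theorem \ref{thm:anti}.

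Next, let $\log\lambda>0$ be the entropy of a rational surface automorphism. By the theorems of Uehara \cite[Section 1]{U}, it is also the entropy of an automorphism $f$ of a blow-up of $\PP^2$ along the smooth locus of a cuspidal cubic, with the following properties. The strict transform $D$ of the cubic is anti-canonical and invariant, and $f$ acts on its smooth locus $\C$ by $t\mapsto\lambda t+c$. The residue of $\eta$ along $D$ is a constant multiple of $dt$, so the determinant of $f$ is $\lambda$.

If $\lambda$ is a Salem number, there is an automorphism $\sigma$ of $\C$ with $|\sigma(\lambda)|=1$. The conjugate of $f$ under $\sigma$ has entropy $\log\lambda$ and determinant $\sigma(\lambda)$, which is not a root of unity. Theorem \ref{thm:exist} now follows from Theorem \ref{thm:anti}, the next example showing that such numbers $\lambda$ exist. \qed

\begin{example}\label{ex:lehmer}
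Let $t$ be a root of Lehmer's polynomial $t^{10}+t^9-t^7-t^6-t^5-t^4-t^3+t+1$ and set
\[
f(x,y)=\Big(y,\frac{y+a}{x+b}\Big),\qquad a=\frac{t-t^3-t^4}{(1+t)^2},\quad b=\frac{1-t^5}{t^2+t^3}.
\]
By \cite{BK1,Mc}, $f$ lifts to an automorphism of a blow-up of $\PP^2$ at ten points of an invariant cuspidal cubic. Its determinant is $t^{-1}$ and $\lambda=1.17628\ldots$ is Lehmer's number. Hence $f$ preserves a smooth volume form for the eight roots $t$ on the unit circle, and no continuous volume form for the two real roots.
\end{example}

\section{The supports of the Green currents and recurrence}

This section collects the dynamical input to Theorems \ref{thm:char} and \ref{thm:analytic}. Lemmas \ref{lem:dense} and \ref{lem:rec} are variants of known results \cite{BS,C1,DS,Mo,BK2}. Proofs are included, since the behavior close to $P$ will be important.

\begin{lem}\label{lem:liou}
Let $\Sigma\subset\C$ be closed and discrete. A holomorphic map $\xi:\C\setminus\Sigma\to X\setminus P$ with $\xi^*T=0$ is constant.
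\end{lem}

\begin{proof}
By formula \eqref{eq:psi}, $\psi\circ\xi\leq0$ and $dd^c(\psi\circ\xi)=\xi^*\kappa$. Thus $\psi\circ\xi$ extends to a subharmonic function on $\C$ which is bounded from above. It is constant, so $\xi^*\kappa=0$.
\end{proof}

\begin{lem}\label{lem:dense}
Let $p\notin P$ be a saddle periodic point, with stable and unstable manifolds $W^s(p)$ and $W^u(p)$. Then $J^+\subset\overline{W^s(p)}$ and $J^-\subset\overline{W^u(p)}$. As a consequence, a continuous invariant function $u$ on $X$ (on $X\setminus P$) is equal to $u(p)$ on $J$ (on $J\setminus P$).
\end{lem}

\begin{proof}
We may assume that $p$ is fixed. There is a parametrization $\xi:\C\to W^s(p)\subset X\setminus P$ with $f(\xi(z))=\xi(\alpha z)$, where $|\alpha|<1$. For any disc $\Delta$ centered at $0$, the mass of $\xi^*T^+$ on $\alpha\Delta$ is $\lambda$ times its mass on $\Delta$. Hence $\xi^*T^+=0$, and Lemma \ref{lem:liou} gives $\xi^*T^-\neq0$. Fix a real test function $\chi$ on $\C$ with $c:=\int\chi^2\xi^*T^->0$ and define positive currents $R_n$ by
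\[
\langle R_n,\omega\rangle:=\lambda^{-n}\int_\C\chi^2\,(f^{-n}\circ\xi)^*\omega .
\]
If $\omega$ is closed, this tends to $c\,[\omega]\cdot\theta^+$, by formula \eqref{eq:conv}. In particular the masses of $R_n$ are bounded. For a smooth one-form $\gamma$, integration by parts and the Cauchy--Schwarz inequality give
\[
|\langle R_n,d\gamma\rangle|\leq C\lambda^{-n/2}\langle R_n,\kappa\rangle^{1/2}.
\]
Any limit point of $(R_n)$ is thus a closed positive current in the class $c\theta^+$ and hence equal to $cT^+$. It is supported in $\overline{W^s(p)}$. The same argument applies to $f^{-1}$. Finally, a continuous invariant function $u$ is equal to $u(p)$ on $W^s(p)\cup W^u(p)$.
\end{proof}

Such points $p$ exist. Indeed, an ergodic measure of positive entropy has only two Lyapunov exponents, so it is hyperbolic by Ruelle's inequality. By Katok's theorem \cite{Ka}, $f$ has a horseshoe, and the horseshoe is not contained in $P$, since $f$ has zero entropy on $P$. We can thus fix, for the rest of the paper, a saddle periodic point $p\notin P$ with a transverse homoclinic point $h$. Note that $h\notin P$ and that, by Smale's theorem, every point of the orbit of $h$ is a limit of saddle periodic points in $X\setminus P$.

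\begin{lem}\label{lem:rec}
The maps $\pi\circ f^{\pm n}$, $n\geq0$, are locally equicontinuous on $X\setminus J^\pm$. If $f$ preserves a continuous volume form, then $J^+=J^-=J$, and for any $x\notin J\cup P$ there are integers $m_j\to\infty$ such that $f^{m_j}$ converges to the identity in a neighborhood of $x$.
\end{lem}

\begin{proof}
Assume that $\{\pi\circ f^n\}_{n\geq0}$ is not equicontinuous at $x\notin J^+$. The Zalcman--Brody rescaling lemma gives affine discs $\ell_j$ shrinking to $x$ and integers $n_j\to\infty$ such that $\pi\circ f^{n_j}\circ\ell_j$ converges locally uniformly to a non-constant map $\C\to Y$. The preimage $\Sigma$ of the finite set $\pi(P)$ is discrete, and on $\C\setminus\Sigma$ the maps $f^{n_j}\circ\ell_j$ converge to a non-constant map $\xi$ into $X\setminus P$. Since $T$ has continuous potentials, $\xi^*T=\lim\lambda^{-n_j}\ell_j^*T^-=0$. This contradicts Lemma \ref{lem:liou}.

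Now let $\mu$ be a continuous invariant volume form and $W$ a connected component of $X\setminus J^+$. Since $\mu$ is finite, $f^k(W)=W$ for some $k\geq1$. Take multiples $n_j$ of $k$ such that $m_j:=n_{j+1}-n_j\to\infty$ and $\pi\circ f^{n_j}$ converges on $W$. The limit is non-constant, because $\mu$ is invariant and the fibers of $\pi$ have measure zero. Hence, on some ball $B\subset W$, the maps $f^{n_j}$ converge to a map $g:B\to X\setminus P$. As $g^*\mu=\mu$, we may assume that $g$ is injective. A small ball $B'\Subset g(B)$ is contained in $f^{n_j}(B)\subset W$ for $j$ large, and $f^{m_j}$ tends to the identity on $B'$. By equicontinuity and the identity principle, $\pi\circ f^{m_j}\to\pi$ on $W$, i.e. $f^{m_j}$ tends to the identity on $W\setminus P$. On this set
\[
T^-=\lim(f^{m_j})^*T^-=\lim\lambda^{-m_j}T^-=0.
\]
Since $T^-$ puts no mass on $P$, we get $J^-\subset J^+$. The reverse inclusion follows by symmetry.
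\end{proof}

\begin{lem}\label{lem:dich}
A connected component of $P$ is either contained in $J$ or disjoint from $J$.
\end{lem}

\begin{proof}
It is enough to prove this for an irreducible component $C$. Assume that there is a point $q\in C\setminus J$. The Stein curve $C\setminus\{q\}$ has a Stein neighborhood $U$ in $X\setminus\{q\}$ \cite{Siu}. The line bundle $\OO(C)$ is trivial on this curve, and a trivializing section extends to a section over $U$. Hence $\OO(C)$ has a smooth metric whose curvature form $\Theta$ vanishes on a neighborhood $U'\Subset U$ of the compact set $C\cap J$. Set $\ell:=\log\|s_C\|^2$, where $s_C$ is the section cutting out $C$, and fix $t_0$ such that $J\cap\{\ell\leq t_0\}\subset U'$.

Let $g$ be a smooth convex function on $\R$ which is constant close to $-\infty$ and satisfies $g(t)=t$ for $t\geq t_0$. The smooth form $\Theta+dd^cg(\ell)$ represents the class of $C$. It vanishes where $\ell\geq t_0$ and equals $g''(\ell)\,d\ell\wedge d^c\ell$ on $U'$. Thus
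\[
\int_Xg''(\ell)\,d\ell\wedge d^c\ell\wedge T=(\theta^++\theta^-)\cdot C=0.
\]
Varying $g$ and using the Cauchy--Schwarz inequality shows that $d\ell\wedge T=0$ on $\{-\infty<\ell<t_0\}$. Each $g''(\ell)T$ is therefore a closed positive current with compact support in $U$. It vanishes, since $U$ carries an exact K\"ahler form. As $T$ puts no mass on $C$, we conclude that $T=0$ on the neighborhood $\{\ell<t_0\}$ of $C$.
\end{proof}

\section{Ricci curvature and the existence of eigenforms}

In this section $\mu$ is a smooth invariant volume form. Denote by $e^{-\phi}$ its density in local holomorphic coordinates. The \emph{Ricci form} $\rho:=dd^c\phi$ is globally defined, is invariant and represents $-K_X$. Hence
\begin{equation}\label{eq:u}
u:=\frac{\rho^2}{\mu}\quad\text{is a smooth invariant function and}\quad\int_Xu\,\mu=K_X^2<0.
\end{equation}

\subsection{A vanishing result for the Ricci curvature}

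The use of Seiberg--Witten theory to rule out indefinite K\"ahler metrics, which enters the next proof, goes back to Petean \cite{Pe}.

\begin{prop}\label{prop:u}
The function $u$ vanishes on $J$ and at all saddle periodic points in $X\setminus P$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:dense}, $u$ takes one and the same value $c$ at all these points. Assume that $c\neq0$ and, passing to an iterate, that $p$ is fixed.

If $J=X$, then $u\equiv c$ and $c<0$, by formula \eqref{eq:u}. Thus $\rho$ is a symplectic form inducing the opposite of the complex orientation. With this orientation $X$ is the connected sum of $\overline{\PP^2}$ and $r\geq10$ copies of $\PP^2$. By Taubes' theorem \cite{Ta}, such a connected sum has no symplectic form compatible with its orientation when $r>1$.

Hence $J\neq X$. Let $U$ be the connected component of $\{u\neq0\}$ containing $p$. It is invariant and contains $J$, by Lemma \ref{lem:dense}. Since $X$ is connected, $U\neq J$, so there is a point $x\in U\setminus(J\cup P)$. On $U$ the form $\rho$ defines a possibly indefinite K\"ahler metric, preserved by $f$. Its bundle $\mathcal F$ of unitary frames is connected. The Levi-Civita connection and the tautological form give an $f$-invariant parallelism on $\mathcal F$, and thus an $f$-invariant Riemannian metric.

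By Lemma \ref{lem:rec} there are $m_j\to\infty$ such that $f^{m_j}e\to e$ for any frame $e$ at $x$. By Section \ref{sec:isom} a subsequence of $f^{m_j}$ converges on all of $\mathcal F$. In particular, the differentials of $f^{m_j}$ at $p$ are bounded along this subsequence. This is impossible, since $p$ is a saddle.
\end{proof}

\begin{prop}\label{prop:flat}
There is a number $t\in\R$ such that the Ricci form of the invariant volume form $e^{-tu}\mu$ vanishes at every point of $J$.
\end{prop}

\begin{proof}
\emph{Step 1: The form $\rho$ and its first derivatives vanish at $p$ and along the orbit of $h$.}

By continuity it is enough to prove this at any saddle periodic point $q\notin P$. Let $\alpha,\beta$ be the eigenvalues at $q$ of an iterate fixing $q$, where $|\alpha|<1$. Since $\mu$ is invariant, $|\alpha\beta|=1$. In a basis of eigenvectors the invariant Hermitian form $\rho_q$ has vanishing diagonal entries. Its determinant vanishes by Proposition \ref{prop:u}, so $\rho_q=0$. The first derivative of $\rho$ at $q$ is then a well-defined invariant covariant three-tensor. The eigenvalues of the action on such tensors have moduli $|\alpha|^{\pm1}$ and $|\alpha|^{\pm3}$, so this tensor vanishes too.

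\emph{Step 2: The quadratic part of $\rho$ at $p$.}

We may assume that $p$ is fixed, with eigenvalues $\alpha,\beta$ as above. Take holomorphic coordinates $(x,y)$ in which the local stable and unstable manifolds are $\{y=0\}$ and $\{x=0\}$, respectively. Let $Q$ be the quartic Taylor term of $\phi$, with the pluriharmonic monomials removed. By Step 1, $\rho-dd^cQ$ vanishes to order three at $p$. Hence $dd^cQ$, and thus also $Q$, is invariant under $(x,y)\mapsto(\alpha x,\beta y)$. Each monomial in $Q$ therefore has degree two in $(x,\bar x)$ and degree two in $(y,\bar y)$. This means that
\[
Q=a|xy|^2+\re\big(bx^2|y|^2+c|x|^2y^2+ex^2\bar y^2\big)
\]
for some $a\in\R$ and $b,c,e\in\C$. Differentiating gives
\begin{equation}\label{eq:hess}
\begin{gathered}
Q_{x\bar x}=a|y|^2+\re(cy^2),\qquad Q_{y\bar y}=a|x|^2+\re(bx^2),\\
Q_{x\bar y}=a\bar xy+bxy+\bar c\bar x\bar y+2ex\bar y.
\end{gathered}
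\end{equation}
For $n$ large, $f^n(h)=(x_n,0)$ with $0\neq x_n\to0$. By Step 1 the function $x\mapsto\phi_{y\bar y}(x,0)$ has a critical point at $x_n$. Dividing its differential by $|x_n|$ and passing to a limit shows that the real quadratic form $Q_{y\bar y}$ has a critical point on the unit circle. It is thus degenerate, i.e. $|b|=|a|$. Applying the same argument to $f^{-n}(h)$ we obtain
\begin{equation}\label{eq:abc}
|b|=|c|=|a|.
\end{equation}

\emph{Step 3: The choice of $t$.}

The quartic Taylor term of $u$ at $p$ is a positive multiple of $Q_{x\bar x}Q_{y\bar y}-|Q_{x\bar y}|^2$. By formula \eqref{eq:hess}, the coefficient of $|xy|^2$ in this polynomial is $-(|b|^2+|c|^2+4|e|^2)$. If $a\neq0$, this coefficient is non-zero, by formula \eqref{eq:abc}. So in any case there is a $t\in\R$ for which the coefficient of $|xy|^2$ in $\phi+tu$ vanishes.

Replace $\mu$ by $e^{-tu}\mu$. Steps 1 and 2 apply to any smooth invariant volume form, so now $a=b=c=0$. By formula \eqref{eq:hess}, all the coefficients of $dd^cQ$ vanish on the two axes. Hence $|\rho_z|=O(\mathrm{dist}(z,p)^3)$ for $z$ on the local stable and unstable manifolds. Given $z\in W^s(p)$ and $\epsilon>0$, the invariance of $\rho$ thus yields
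\[
|\rho_z|\leq\|Df^n(z)\|^2\,|\rho_{f^n(z)}|\leq C(|\beta|+\epsilon)^{2n}(|\alpha|+\epsilon)^{3n}.
\]
Since $|\beta|^2|\alpha|^3=|\alpha|<1$, the right hand side tends to zero for $\epsilon$ small. Therefore $\rho$ vanishes at all points of $W^s(p)$ and, likewise, of $W^u(p)$. By Lemma \ref{lem:dense} it vanishes on $J$.
\end{proof}

\subsection{A Hartogs type result}

The next proof uses the standard duality method for solving the $\bar\partial$-equation with a support condition. No regularity of $J$ is needed.

\begin{prop}\label{prop:hartogs}
Let $\rho$ be a smooth closed $(1,1)$-form on $X$ which vanishes at every point of $J$. Then there is a current $\vartheta$ of bidegree $(1,0)$ on $X\setminus P$ such that $\bar\partial\vartheta=\rho$.
\end{prop}

\begin{proof}
The complement $\Omega:=X\setminus J$ of the support of a closed positive $(1,1)$-current is locally pseudoconvex \cite{FS}. Let $H$ be the support of an ample divisor containing $P$. By the Docquier--Grauert theorem $\Omega\setminus H$ is Stein, and there $dd^c\psi=\kappa$. Fix $N$ so large that the bundle $\Omega^1_X\otimes K_X^{-1}$, endowed with $e^{-N\psi}$ times the metric induced by $\kappa$, has Nakano curvature at least $\kappa$ on $\Omega\setminus H$. Set
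\[
\|\tau\|^2:=\int_\Omega|\tau|^2e^{-N\psi}\kappa^2 .
\]
By the $L^2$-estimates \cite[Thm VIII.6.1]{De}, for $q=1,2$ any $\bar\partial$-closed $(1,q)$-form $\tau$ of finite norm can be written as $\bar\partial\beta$ on $\Omega\setminus H$, with $\|\beta\|\leq C\|\tau\|$. Since $\psi\leq0$, forms of finite norm are in $L^2(\Omega)$. Hence the equation holds on all of $\Omega$ \cite[Lemma VIII.7.3]{De}.

We claim that
\begin{equation}\label{eq:stokes}
\int_\Omega\rho\wedge\bar\partial\gamma=0
\end{equation}
for any $(1,0)$-form $\gamma$ such that $\gamma$ and $\bar\partial\gamma$ are in $L^2(\Omega)$. Let $\chi_\epsilon:X\to[0,1]$ be smooth, equal to $0$ close to $J$ and to $1$ where $\mathrm{dist}(\cdot,J)\geq\epsilon$, with $|d\chi_\epsilon|\leq C/\epsilon$. By assumption $|\rho|\leq C\,\mathrm{dist}(\cdot,J)$, so
\[
\Big|\int_\Omega\chi_\epsilon\rho\wedge\bar\partial\gamma\Big|=\Big|\int_\Omega\bar\partial\chi_\epsilon\wedge\rho\wedge\gamma\Big|\leq C\int_{\{0<\mathrm{dist}(\cdot,J)<\epsilon\}}|\gamma|\,\kappa^2 .
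\]
Letting $\epsilon\to0$ proves the claim.

Now let $\tau$ be a test form of bidegree $(1,2)$ on $X\setminus P$. It has finite norm and is $\bar\partial$-closed for degree reasons. Choose $\beta$ of finite norm with $\bar\partial\beta=\tau$ on $\Omega$ and set
\[
\int_X\vartheta\wedge\tau:=\int_\Omega\rho\wedge\beta .
\]
Two choices of $\beta$ differ by a form $\bar\partial\gamma$ with $\gamma$ of finite norm. So the right hand side is independent of the choice, by formula \eqref{eq:stokes}. It is linear in $\tau$ and bounded by $C\|\tau\|$, and thus defines a current $\vartheta$ on $X\setminus P$. If $\beta$ is a test form of bidegree $(1,1)$ on $X\setminus P$, then
\[
\int_X\bar\partial\vartheta\wedge\beta=\int_X\vartheta\wedge\bar\partial\beta=\int_\Omega\rho\wedge\beta=\int_X\rho\wedge\beta,
\]
where the last equality uses that $\rho$ vanishes on $J$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:char}}

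The sufficiency was proved in Proposition \ref{prop:glue}. Conversely, assume that $f$ preserves a smooth volume form. By Propositions \ref{prop:flat} and \ref{prop:hartogs}, the class $-K_X$ is represented by a smooth form $\rho$ which equals $\bar\partial\vartheta$ on $X\setminus P$. The current $\rho-d\vartheta=-\partial\vartheta$ is closed and of bidegree $(2,0)$, so it is a holomorphic two-form on $X\setminus P$.

If this form vanishes identically, then the class of $K_X$ restricts to zero in $H^2(X\setminus P,\C)$. It is then a linear combination of the components of $P$, necessarily with rational coefficients. Since $\mathrm{Pic}(X)=H^2(X,\Z)$, a multiple of $K_X$ is trivial on $X\setminus P$. Thus, whether or not the two-form vanishes,
\[
H^0(X\setminus P,mK_X)\neq0
\]
for some $m\geq1$. As $Y$ is normal and $\pi(P)$ is finite, this is the space of global sections of the double dual of the coherent sheaf $\pi_*\OO(mK_X)$. In particular, it is finite dimensional and its elements are meromorphic along $P$. An eigenvector of $f^*$ in this space is an eigenform $\eta$. Denote its multiplier by $\delta$.

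Let $\mu$ be any continuous invariant volume form. The function $w:=|\eta|^{2/m}/\mu$ is positive and continuous on $X\setminus P$, and $w\circ f=|\delta|^{2/m}w$. Evaluating along the orbit of $p$ gives $|\delta|=1$. Hence $w=w(p)$ on $J\setminus P$, by Lemma \ref{lem:dense}.

Let $C$ be a component of the divisor of $\eta$. At a general point of $C$ the function $w$ tends to $0$ or to $\infty$. Close to that point $J$ is thus contained in $P$ and hence empty, since $T$ puts no mass on $P$. By Lemma \ref{lem:dich} the divisor of $\eta$ is supported on the union $Z$ of those connected components of $P$ which are disjoint from $J$. In particular, $w$ is continuous on $J$, in which $J\setminus P$ is dense. So $w$ is constant on $J$, which is the last statement of the theorem.

Finally, $\pi(Z)$ is a finite invariant set with preimage $Z$, and by Lemma \ref{lem:rec} the maps $\pi\circ f^n$, $n\in\Z$, are equicontinuous along $Z$. As $\pi$ is proper, $Z$ is Lyapunov stable. By Proposition \ref{prop:glue} it is contained in the Fatou set. \qed

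\section{A non-existence result for real-analytic invariant volume forms}

Theorem \ref{thm:analytic} will be deduced from the following result about first integrals. Levi-flat hypersurfaces were used by Bedford--Kim \cite{BK3} for the related purpose of showing that the Julia sets of H\'enon maps are not semianalytic.

\begin{prop}\label{prop:integral}
If $f$ preserves a continuous volume form, then every invariant real-analytic function $u:X\to\R$ is constant.
\end{prop}

\begin{proof}
Assume that $u$ is non-constant and that $p$ is fixed. By Lemma \ref{lem:dense} we may assume that $u=0$ on $J$. By Lemma \ref{lem:rec}, $J^+=J^-=J$. The same lemma shows that $W^s(p)\subset J$, since no sequence $f^{m_j}$ with $m_j\to\infty$ tends to the identity close to a point of $W^s(p)$. Let $k\geq1$ be the minimal order of vanishing of $u$ at the points of $J$, and $J'$ the subset of $J$ where it is attained. The set $J'$ is non-empty, invariant and open in $J$.

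\emph{Step 1: The Green currents close to a point $z\in J'$.}

Some partial derivative $\varrho$ of $u$ of order $k-1$ has non-zero differential at $z$, and it vanishes on $J$. Thus $J$ is locally contained in the smooth real-analytic hypersurface $M_z:=\{\varrho=0\}$. Since $T$ has continuous potentials, its mass on balls of radius $\epsilon$ is $o(\epsilon^2)$, uniformly. Hence no non-empty open subset of $J$ is contained in a real-analytic set of real dimension at most two. In particular, the germ $M_z$ is uniquely determined by $J$.

Differentiating the identity $\varrho T^\pm=0$ gives $\partial\varrho\wedge T^\pm=0$ and $\partial\bar\partial\varrho\wedge T^\pm=0$. By the first equation $T^\pm$ is a positive measure times $i\partial\varrho\wedge\bar\partial\varrho$. By the second one the Levi form of $M_z$ vanishes on $J$, and hence identically. By Cartan's theorem on real-analytic Levi-flat hypersurfaces there are holomorphic coordinates $(v,w)$ centered at $z$ in which $M_z=\{\im w=0\}$. Since $T^\pm$ is closed and $dw\wedge T^\pm=0$, we can write
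\[
T^\pm=\int_\R[w=t]\,dm_z^\pm(t),
\]
where $m_z^\pm$ are germs of measures on the space of local complex leaves of $M_z$. They have no atoms and, since $J^+=J^-$, they have the same support, which contains $0$.

\emph{Step 2: There is a path in $W^s(p)\cap J'$ from some point $z$ to $f^n(z)$, with $n\geq1$.}

Let $\xi:\C\to W^s(p)$ be a parametrization with $f(\xi(x))=\xi(\alpha x)$. The set $\Sigma:=\xi^{-1}(J\setminus J')$ is defined by the vanishing of the derivatives of $u$ of order $k$. It is thus real-analytic, and it is invariant under multiplication by $\alpha$. Moreover $\Sigma\neq\C$, as $W^s(p)$ is dense in $J$. The complement of $\Sigma$ in the unit disc is a bounded semianalytic set and so has finitely many connected components. For $x$ in this complement, two of the points $\alpha^jx$, $j\geq0$, lie in the same component. This proves Step 2.

\emph{Step 3: Conclusion.}

Along the path, $W^s(p)$ is locally a complex leaf of the hypersurfaces in Step 1. The holonomy along the path identifies the local leaf spaces at $z$ and at $f^n(z)$, and takes $m^\pm_z$ to $m^\pm_{f^n(z)}$. The map $f^n$ gives a second identification, under which $m^\pm_{f^n(z)}$ pulls back to $\lambda^{\pm n}m_z^\pm$. Compose the second identification with the inverse of the first, and take the square of the result. This gives an increasing germ of a homeomorphism $\sigma$ of $(\R,0)$ such that
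\[
m_z^\pm(\sigma(I))=\lambda^{\pm2n}m_z^\pm(I)
\]
for all small intervals $I$ containing $0$. The common support of $m_z^\pm$ accumulates at $0$, say from the right. For small $t>0$ both measures thus give positive mass to $I=[0,t]$. But then the equation for $m_z^+$ forces $\sigma(t)>t$, while the equation for $m_z^-$ forces $\sigma(t)<t$. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:analytic}}

Assume that $\mu$ is a real-analytic invariant volume form. Then the invariant function $u=\rho^2/\mu$ is real-analytic and hence constant, by Proposition \ref{prop:integral}. By Proposition \ref{prop:u} the constant is zero, which contradicts formula \eqref{eq:u}. \qed

\end{document}
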